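\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\VV}{\mathbb V}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\DD}{\mathcal D}
\newcommand{\md}{{\mathcal M}_3}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Qp}{\overline{\QQ}_p}
\newcommand{\Tr}{\mathrm{Tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[]{The motives of local systems on the moduli of curves of genus three are not of regular type}
\author{Claude}
\date{Autonomous unpublished manuscript}

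\begin{abstract}
We show that for large odd $k$ the cohomology of the local system $\VV_{k,k,k}$ on $\md$, and with it the cohomology of $\Mb_{3,3k}$, is not a sum of tensor constructions on Siegel modular forms of any degree, or on regular self-dual automorphic forms of any rank. The proof calculates a pairing defined by crystalline Frobenius in terms of superspecial curves, where Serre's obstruction enters as a sign.
\end{abstract}

\maketitle

\section{Introduction}

The cohomology of the symplectic local systems $\VV_\lambda$ on the moduli space $\mathcal M_g$ of curves, or equivalently that of the spaces $\Mb_{g,n}$, is a source of motives with good reduction at every prime. One would like to know which motives these are. For $g\le 2$ they can be written, up to semisimplification, in terms of elliptic and Siegel modular forms, see \cite{Pet}. On the moduli space $\A_g$ of abelian varieties the Euler characteristics of the local systems are accounted for by regular self-dual automorphic forms, cf.\ \cite{BFG,Tai}. The first case without such a description is that of the local systems of odd weight on $\md$. These have no cohomology on $\A_3$, while their Euler characteristics on $\md$, determined by Bergstr\"om and van der Geer in \cite{BvdG}, grow quickly.

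By counting points, Bergstr\"om, Faber and van der Geer found motives for $\lambda=(11,3,3)$ and $(7,7,3)$ that do not belong to Siegel modular forms of degree at most three, see \cite{FP,vdG,CFG}. These motives appear to correspond to cusp forms on $\mathrm{SO}(7)$ of Chenevier and Renard \cite{CR}. They are thus still regular and self-dual, and each carries exactly one Teichm\"uller modular form. This suggests that the picture for $\A_g$ might persist on $\md$ if one allows more groups: a basis of eigenforms, with one self-dual motive for each.

We prove that it does not. For $\lambda=(k,k,k)$ with $k$ odd and large, any part of the $p$-adic cohomology that is assembled from regular self-dual automorphic forms, on groups of arbitrary rank, misses a fixed positive proportion of the holomorphic forms (Theorem \ref{main}). Here $p$ runs through a set of primes of positive density, starting with $p=11$. We also find that these holomorphic forms admit no theory of Hecke operators with multiplicity one, and that the motives in question occur in every genus $g\ge 3$.

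Our tool is the bilinear form $B(f,g)=\langle \varphi f,g\rangle$ on holomorphic forms, with $\varphi$ the crystalline Frobenius. A decomposition into eigenforms forces $B$ to be symmetric. We show that, for forms vanishing to high order on the hyperelliptic locus and the boundary, $B$ is approximately a sum over the superspecial plane quartics of Bergman inner products. A quartic with the maximal number of points over $\FF_{p^2}$ contributes a symmetric term, and one with the minimal number an alternating term. The difference between the two is Serre's obstruction \cite{LS}.

For elliptic modular forms the pairing $B$, and its expression by residues on the supersingular annuli, go back to Coleman \cite{Col}. We calculate with local liftings of Frobenius as Deligne and Illusie do in \cite{DI}, and the function $\theta$ of Section \ref{tube} is the determinant of the basic differential modular form of Barcau and Buium \cite{BB}. The idea that supersingular points distinguish congruence covers from other covers is Ihara's \cite{Iha}. An analogue of our result for one noncongruence modular curve is Kibelbek's example \cite{Kib}.

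\section{The Galois representation of a local system}

Let $\EE$ be the Hodge bundle on $\Mb_3$ and $L=\det \EE$. For an odd integer $k\ge 1$ we put $n=3k$ and $w=n+6$, so that $w$ is odd, and we define
$$
S_k=H^0(\Mb_3\otimes \QQ,\,\Omega^6\otimes L^k).
$$
This is the space of Teichm\"uller modular forms of weight $k+13$ that vanish twice along the boundary. Its dimension is $O(k^6)$. We use the same symbol after an extension of scalars.

Let $p$ be a prime and $\VV_{k,k,k}$ the $p$-adic local system of weight $n$ on $\md$ associated to the partition $(k,k,k)$. We write
$$
T_k=H^6_!(\md\otimes\overline{\QQ},\VV_{k,k,k})\otimes \Qp
$$
for the image of compactly supported cohomology in ordinary cohomology. By a representation we mean a continuous representation $V$ of $\mathrm{Gal}(\overline{\QQ}/\QQ)$ over $\Qp$ that is crystalline at $p$. Its Fontaine module $D(V)$ carries a linear Frobenius $\varphi$ and a Hodge filtration $F^\bullet$. The inclusion $L^k\subset \EE^{\otimes n}$ makes elements of $S_k$ into holomorphic $w$-forms on $\Mb_{3,n}$. By the comparison theorem \cite{Fal,Tsu} we thus have $S_k\subset F^wD(V)$ for $V=T_k$ and for $V=H^w(\Mb_{3,n}\otimes\overline{\QQ},\Qp)$, cf.\ \cite[\S 13]{CFG}.

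We call a representation $N$ \emph{elementary} if it is semisimple, if for some $v$ it has a perfect $(-1)^v$-symmetric equivariant pairing $N\times N\to\Qp(-v)$, and if the last non-zero step of the Hodge filtration of $D(N)$ is a line. A direct sum of elementary representations is said to be of \emph{regular type}.

This class is closed under tensor products, duals and Tate twists. It contains the representation attached to any regular algebraic self-dual cusp form of level one on any $\mathrm{GL}(m)$; for the sign of the pairing see \cite{BC}. It contains the spin representation of any Siegel eigenform of level one and cohomological weight, cf.\ \cite{Tai}.

It also contains the tensor constructions on these. Indeed, let $G$ be a connected reductive group whose Weyl group contains $-1$ (on the root lattice), for example a product of groups $\mathrm{GSp}(2m)$, $\mathrm{GSpin}(2m+1)$ and $\mathrm{GSpin}(4m)$. Let $\varrho$ be a semisimple crystalline $G$-valued representation with regular Hodge--Tate cocharacter. Suppose that $r_1,\dots,r_j$ are irreducible representations of $G$ whose semi-invariant forms make the $r_i\circ\varrho$ elementary. Then $r\circ\varrho$ is elementary for each irreducible constituent $r$ of $r_1\otimes\cdots\otimes r_j$, because the sign of $r$ is the value of a central element and the highest weight of $r$ has multiplicity one.

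A smooth plane quartic over $\FF_{p^2}$ is called \emph{minimal} if it has $p^2+1-6p$ rational points. We shall see in Lemma \ref{example} that one exists for every odd $p\equiv 2 \pmod 3$ such that $-13$ is a square modulo $p$, for instance for $p=11$.

\begin{theorem}\label{main}
Let $p\ge 11$ be a prime for which there is a minimal quartic over $\FF_{p^2}$. For all sufficiently large odd $k$, neither $T_k$ nor $H^{3k+6}(\Mb_{3,3k}\otimes\overline{\QQ},\Qp)$ is of regular type. More precisely, there is a constant $c>0$, independent of $k$, such that for each subrepresentation $V$ of regular type of either space, $D(V)\cap S_k$ has codimension at least $c\,k^6$ in $S_k$.
\end{theorem}

From now on we assume $p\ge 11$.

\section{The Frobenius pairing}

By \cite{PdJ} there is a smooth projective scheme $X$ over $\ZZ[1/3]$ with an action of a finite group $\Gamma$ and an invariant morphism $X\to\Mb_3$ that is a $\Gamma$-torsor over $\md$, such that the boundary is a relative normal crossing divisor. After blowing up strata we may assume that its components are smooth. Let $\mathcal C\to X$ be the stable curve and let $Y$ be a projective toroidal resolution of its $n$-th fibre power. It is smooth of relative dimension $w$. Since toric singularities are rational, we have
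$$
H^0(Y,\Omega^w)=H^0(X,\Omega^6\otimes\EE^{\otimes n}),\qquad
H^w(Y,\mathcal O)=H^6(X,(\EE^\vee)^{\otimes n}).
$$
For $f,g\in H^0(X\otimes\QQ_p,\Omega^6\otimes L^k)$ we define
$$
B(f,g)=\langle \varphi f,g\rangle ,
$$
using the Frobenius and the cup product of $H^w_{\rm dR}(Y\otimes\QQ_p)$. We extend $B$ bilinearly to $\CC_p$. The $\Gamma$-invariant sections form the space $S_k$.

The cup product is alternating. It pulls back to $H^w(\Mb_{3,n})$ by the graph of the rational map from $Y$ to $\Mb_{3,n}$. It also descends to the subquotient $H^w_!(Y^0)$ of $H^w(Y)$, where $Y^0$ is the part over $\md$, and $T_k$ is a summand of $H^w_!(Y^0)$ cut out by algebraic correspondences. Hence both spaces in Theorem \ref{main} carry an alternating equivariant pairing with values in $\Qp(-w)$ for which $\langle\varphi f,g\rangle=B(f,g)$ on $S_k$.

\begin{lemma}\label{symmetric}
Let $V$ be of regular type and pure of odd weight $w$, with $F^{w+1}D(V)=0$. For every alternating equivariant pairing $V\times V\to\Qp(-w)$, perfect or not, the form $\langle\varphi f,g\rangle$ on $F^wD(V)$ is symmetric.
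\end{lemma}

\begin{proof}
Write $V=\bigoplus N\otimes M_N$ with $N$ running over irreducible representations. The component of $N$ can pair only with the component of $N'=N^\vee(-w)$, and it contributes to our form only if $F^wD(N)$ and $F^wD(N')$ are both non-zero. Assume this, and take an elementary summand of $V$ that contains $N$. It is self-dual, so it also contains $N'$. Since its $F^w$ is a line, we find that $N\cong N'$, that $N$ occurs in it once, and that $F^wD(N)$ is a line. The alternating self-duality of the summand therefore restricts to one of $N$. By Schur's lemma the pairing on $N\otimes M_N$ is the product of this with a symmetric form on $M_N$. On $F^wD(N)\otimes M_N$ our form is a multiple of the latter.
\end{proof}

An isotropic subspace for an alternating form of rank $r$ has codimension at least $r/2$. So Theorem \ref{main} follows from the lemma and the next result, whose proof is completed in Section \ref{serre}.

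\begin{theorem}\label{rank}
Suppose that there is a minimal quartic over $\FF_{p^2}$. There is a constant $c>0$ such that for all sufficiently large odd $k$ the form $B(f,g)-B(g,f)$ on $S_k$ has rank at least $c\,k^6$.
\end{theorem}

\section{The tube around the graph of Frobenius}\label{tube}

We now view $X$ as a rigid space over $\CC_p$, with $|p|=1/p$, and we measure sections and matrices by means of the integral structures. Let $W=W(\overline{\FF}_p)$ and let $F$ be the Frobenius endomorphism of $X\otimes\FF_p$.

The non-hyperelliptic smooth curves form an affine open subscheme $U\subset X\otimes\ZZ_p$. The discriminant of ternary quartics gives a section $\chi$ of $L^9$ that is invertible on $U$ and vanishes on its complement; it is the form $\chi_9$ of \cite{Ich,CFG}. On $U$ the Kodaira--Spencer map $\mathrm{Sym}^2\EE\to\Omega^1_X(\log)$ is an isomorphism.

Let $\HH$ be the first logarithmic de Rham cohomology of $\mathcal C/X$, with its connection and its perfect alternating pairing, for which $\EE$ is Lagrangian. Locally we choose \'etale coordinates $x_1,\dots,x_6$ over $\ZZ_p$ such that the boundary is $x_1\cdots x_r=0$, and we let $\Phi$ be the lifting of $F$ with $\Phi^*x_j=x_j^p$. There is a horizontal map $\varphi\colon\Phi^*\HH\to\HH$ with
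\begin{equation}\label{crystal}
\langle\varphi a,\varphi b\rangle=p\langle a,b\rangle,\qquad \varphi(\Phi^*\EE)\subset p\HH ,
\end{equation}
see \cite{Kat}. Over such a chart let $T$ be the relative open polydisc $|u|<p^{-1/4}$. A point $(x,u)$ of $T$ determines a second point $y$ of $X$, near $\Phi(x)$, by
$$
y_j=x_j^p(1+u_j)\quad (j\le r),\qquad y_j=x_j^p+u_j\quad (j>r).
$$
These polydiscs glue to a bundle $T\to X$, $(x,y)\mapsto x$. Since $p\ge 11$, parallel transport from $y$ to $\Phi(x)$ converges, and is congruent to the identity, on the larger polydisc $|u|<p^{-1/10}$. We get a map $\varphi\colon\HH_y\to\HH_x$ that is independent of the chart. Let $\theta\colon L_y\otimes L_x\to\mathcal O_T$ be the determinant of the pairing $p^{-1}\langle\varphi a,b\rangle$ on $\EE_y\times\EE_x$.

For sections $f,g$ of $\Omega^6_X\otimes L^k$ we put
$$
\omega(f,g)=\theta^k\,f(y)\,g(x)\in H^0(T,\Omega^6_{T/X}\otimes\Omega^6_X).
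$$
By the Poincar\'e lemma the complex $\Omega^\bullet_{T/X}$ pushes forward to a resolution of $\mathcal O_X$. Hence $\omega(f,g)$ has a class in $H^6(X,\Omega^6_X)$.

\begin{proposition}\label{trace}
Up to a non-zero factor that depends only on $k$, we have $B(f,g)=\Tr\,[\omega(f,g)]$.
\end{proposition}

\begin{proof}
Since $g$ is a holomorphic form of top degree, $B(f,g)$ is the Serre duality pairing of $g$ with the image of $\varphi f$ in $H^w(Y,\mathcal O)$. This image can be calculated in logarithmic crystalline cohomology. The canonical class splits the relative cohomology of $\mathcal C/X$, so by the K\"unneth formula $H^6(X,\HH^{\otimes n})$ is a summand there. It is stable under $\varphi$ and contains $f$. Its map to $H^w(Y,\mathcal O)$ comes from the projection of the de Rham complex onto its term of degree zero, followed by $\HH^{\otimes n}\to(\EE^\vee)^{\otimes n}$.

The Frobenius of $H^6(X,\HH^{\otimes n})$ is obtained by pulling back to $T$ along $y$, applying $\varphi^{\otimes n}$, and inverting the pull back along $x$, cf.\ \cite{Shi}. On $T$ the projection onto degree zero corresponds to the projection of the de Rham complex onto $\Omega^\bullet_{T/X}$. Pairing with $g$ now gives $\omega(f,g)$, up to $p^{3k}$ and the normalization of $L^k\subset\EE^{\otimes n}$.
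\end{proof}

We rescale $B$ so that this factor is $1$.

\subsection{Period coordinates}
Choose locally a Lagrangian complement $G$ to $\Phi^*\EE$ in $\Phi^*\HH$ and put $P=p^{-1}\varphi(\Phi^*\EE)$ and $Q=\varphi(G)$. By \eqref{crystal} these are isotropic and in perfect duality, so $\HH=P\oplus Q$ and $Q=P^\vee$. After transport, $\EE_y$ is the graph of a symmetric map $\Phi^*\EE\to G$. Then $\varphi(\EE_y)$ spans the graph of a symmetric map $\delta\colon P\to Q$, whose matrix is $p^{-1}$ times that of the former. Up to a function of absolute value one we have
\begin{equation}\label{theta}
\theta=\det(M+\delta h),
\end{equation}
where $M$ and $h$ are the integral matrices of the pairings $P\times\EE$ and $Q\times\EE$. Modulo $p$ the matrix $h$ is the Hasse--Witt matrix. Two liftings of $F$ agree modulo $p$. Hence the number $|h(x)|$ is independent of the choices if it exceeds $1/p$, and so are the sets $|\delta|\le R$ for $R\ge 1$. They contain the set $|u|\le 1/p$.

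Let $\Sigma\subset U(\overline{\FF}_p)$ be the finite set of superspecial points, that is, the zero set of $h$. Take $s\in\Sigma$ and put $s'=F(s)$. Let $D$ and $D'$ be the first crystalline cohomology groups over $W$ of the curves at $s$ and $s'$, with the linear map $\varphi\colon D'\to D$. Choose a symplectic basis $e'_i,v'_i$ of $D'$ such that the $e'_i$ lift the Hodge filtration. The formulas
\begin{equation}\label{normal}
\varphi e'_i=-p\,v_i,\qquad \varphi v'_i=e_i
\end{equation}
define a symplectic basis of $D$. Since $h$ vanishes at $s$, the $e_i$ again lift the Hodge filtration. We call this a \emph{normal form} at $s$.

Near a $W$-point lifting $s$ we trivialize $\HH$ by $D$. Then $\EE_x$ has a basis $e_i+\sum_j z_{ij}v_j$ with $z$ a symmetric matrix, and we denote the exterior product of this basis by $e$. We define $z'$ and $e'$ at $s'$ in the same way. The estimate in the proof below shows that $z$ is an isometric coordinate on the open polydisc of radius $p^{-1/4}$. We put
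$$
\Delta_s=\{|z|\le p^{-1/3}\}.
$$
Over $\Delta_s$ we may take for $P$ and $Q$ the spans of the $v_i$ and of the $e_i$; this changes $\delta$ by an integral translation. We then find
\begin{equation}\label{model}
h=z,\qquad \delta=-z'/p,\qquad \theta(e',e)=\det(1-\delta z).
\end{equation}

\begin{lemma}\label{rho}
There is a number $\rho<1$ in $p^{\QQ}$ such that the following holds for all $x$ with $|\chi(x)|\ge\rho$.
\begin{enumerate}
\item The map $u\mapsto\delta$ is an open immersion of $T_x$, and its image contains the ball $|\delta|\le p^{2/3}$.
\item If $|h(x)|\le p^{-1/3}$, then $x\in\Delta_s$ for some $s\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $p\delta$ is bounded by $1$ for $|u|<p^{-1/10}$. By the Cauchy estimates its terms of degree at least two have Lipschitz constant at most $p^{-1/20}$ on $T_x$. Its linear term $\Lambda$ is the dual of the Kodaira--Spencer map at $\Phi(x)$. The determinant of that map divides a power of $\chi$, and $|\chi(\Phi x)|=|\chi(x)|^p$ if $\rho^p>1/p$. For $\rho$ close to $1$ we thus have $|\Lambda^{-1}|<p^{1/20}$. By the inverse function theorem $p\delta$ is an open immersion whose image contains the open ball of radius $p^{-3/10}$. This proves (1).

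On the special fibre minus $\Sigma$, a fixed power of $\chi$ lies in the ideal of the entries of $h$. For $\rho$ close to $1$ a point $x$ as in (2) therefore reduces to some $s\in\Sigma$. By \eqref{model} the entries of $h$ generate the maximal ideal of $s$ in the special fibre, so $x\in\Delta_s$.
\end{proof}

\subsection{A contraction}
Away from the superspecial points the fibres of $T$ can be contracted into the zero set of $\theta$. Let
$$
\JJ^\bullet=\theta\,\Omega^\bullet_{T/X}+d\theta\wedge\Omega^{\bullet-1}_{T/X}.
$$
Forms on a closed relative ball will always be assumed to overconverge in the direction of the fibres.

\begin{lemma}\label{contract}
Consider an affinoid on which $|\chi|\ge\rho$ and $|h|\ge p^{-1/2}$, and on which a fixed entry of $h$ has absolute value $|h|$. The relative de Rham complex of the ball $|\delta|\le 1/|h|$ has a contracting homotopy that preserves $\JJ^\bullet$. It is given by integration along polynomial homotopies of the ball, which end in a section where $\theta$ vanishes.
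\end{lemma}

\begin{proof}
Write the basis vector of $\EE$ that belongs to the given entry as $a+b$ with $a\in P$ and $b\in P^\vee$. Then $|a|=|h|$ and $|b|\le 1$. Dividing a coordinate on $P$ by the given entry we get $l\in P^\vee$ with $l(a)=1$ and $|l|=1/|h|$. The symmetric form
$$
\delta_0=b\otimes l+l\otimes b-b(a)\,l\otimes l
$$
lies in the ball and satisfies $\delta_0a=b$. Let $m_t$ be the endomorphism of $P$ that multiplies $a$ by $t$ and fixes $\ker l$. It is integral for $|t|\le 1$. Hence
$$
\Psi_t(\delta)=\delta_0+(\delta-\delta_0)(m_t\,\cdot\,,m_t\,\cdot\,)
$$
is a homotopy of the ball, with $\Psi_1$ the identity.

We claim that $\theta(\Psi_t\delta)=t^2\theta(\delta)$, with $\theta$ as in \eqref{theta}. Up to a factor independent of $\delta$, the function $\theta$ is the determinant of the map $\EE\to P^\vee$ that sends $a'+b'$ to $\delta a'-b'$. Complete $a+b$ to a basis of $\EE$ by two vectors $a_j+b_j$ with $a_j\in\ker l$, and complete $a$ to a basis of $P$ by a basis of $\ker l$. Since $\EE$ is isotropic we have $(\delta_0a_j-b_j)(a)=b(a_j)-b_j(a)=0$. So the first row and the first column of our matrix consist of values of $(\delta-\delta_0)(a,\cdot)$. The map $\Psi_t$ multiplies this row and this column by $t$ and leaves the rest unchanged. This proves the claim.

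It follows that integration along $\Psi_t$ preserves $\JJ^\bullet$. The image of $\Psi_0$ is the intersection of the ball with an affine subspace through $\delta_0$ on which $\theta=0$. We contract it linearly to $\delta_0$; this second homotopy kills $\JJ^\bullet$.
\end{proof}

\section{Calculating the pairing}

Let $\DD$ be the bounded domain of complex symmetric $3\times 3$ matrices of operator norm $\|z\|<1$, with Lebesgue measure in the coordinates $z_{ij}$, $i\le j$. For monomials $a$ and $b$ we put
$$
(a,b)_k=\pi^{-6}\int_{\DD}a(\bar z)\,b(z)\det(1-\bar zz)^k .
$$
Monomials of different degree are orthogonal. The reproducing kernel of this inner product is
\begin{equation}\label{kernel}
(k+1)(k+2)(k+3)(2k+3)(2k+4)(2k+5)\,\det(1-z\bar\zeta)^{-k-4},
\end{equation}
see \cite{Hua,FK}. Its coefficients form the inverse of the Gram matrix. So the Gram matrix is rational and symmetric, and its inverse has integral entries. We extend $(a,b)_k$ bilinearly to polynomials over $\CC_p$ and define
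$$
J_k(a,b)=\pm\, p^6\,\bigl(a(-p\,\cdot\,),\,b\bigr)_k ,
$$
with a universal sign that is fixed in the proof below. This form is again symmetric.

Fix $s\in\Sigma$ and a normal form at $s$. On $\Delta_s$ and $\Delta_{s'}$ we trivialize $\Omega^6\otimes L^k$ by $e^k\,dz$ and $(e')^k\,dz'$, where $dz=\bigwedge_{i\le j}dz_{ij}$. For sections $f,g$ and polynomials $a,b$ let $\varepsilon$ be the largest of the numbers
$$
\sup_X|f|\cdot\sup_{|\chi|\le\rho}|g|,\qquad
\sup_{\Delta_{s'}\times\Delta_s}|f(y)g(x)-a(z')b(z)|,\qquad
\sup_{\Delta_{F(t)}\times\Delta_t}|f(y)g(x)|,
$$
where $t$ runs through $\Sigma\setminus\{s\}$.

\begin{proposition}\label{local}
For each $\eta>0$ there is a constant $C$ such that for all $k\ge 1$ and all $f,g,a,b$ we have
$$
|B(f,g)-J_k(a,b)|\le C\,(1+\eta)^k\,\varepsilon .
$$
\end{proposition}

\begin{proof}
We write $\omega=\omega(f,g)$ and construct a \v{C}ech cocycle for its class by means of operators that do not depend on $k$.

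\emph{The covering.} We cover $X$ by finitely many affinoids $X_i$. Over each we choose a closed relative ball $T_i\subset T$ and a contracting homotopy $R_i$ of its de Rham complex. There are three kinds.
\begin{enumerate}
\item[(a)] Affinoids as in Lemma \ref{contract} that cover the set where $|\chi|\ge\rho$ and $|h|\ge p^{-1/2}$, with the ball and the homotopy of that lemma.
\item[(b)] For each $t\in\Sigma$ the polydisc $|z|\le p^{-1/2}$ in $\Delta_t$, with the ball $|\delta|\le p^{1/2}$ and the linear contraction to $\delta=0$.
\item[(c)] Affinoids that cover the set $|\chi|\le\rho$, with the ball $|u|\le 1/p$ and the linear contraction to $u=0$.
\end{enumerate}
By Lemma \ref{rho} the balls are defined and the $X_i$ cover $X$. We arrange that the polydisc (b) at $t$ meets only six other members, namely the sets
$$
p^{-1/2}\le|z|=|z_{ij}|\le p^{-1/3}\qquad (i\le j),
$$
on which we use the normal form. On overlaps the balls of kinds (a) and (b) agree, and they contain those of kind (c). If we put the indices of kind (c) last, then $T_j\subset T_i$ over $X_i\cap X_j$ for $i<j$. By \eqref{theta} we have $|\theta|\le 1$ on every $T_i$. Hence $|\theta|\le 1+\eta$ on slightly larger balls $T_i^+$.

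\emph{The cocycle.} For a set $I$ of indices write $X_I=\bigcap_{i\in I}X_i$, and let $\partial$ be the \v{C}ech differential. Put $\beta_i=R_i\omega$. For $2\le\#I\le 6$ define inductively
$$
\beta_I=\pm R_i(\partial\beta)_I,\qquad i=\max I ,
$$
with the signs of the double complex. This is a form of degree $6-\#I$ on $T_i$ over $X_I$. For $\#I=7$ the function $c_I=\pm(\partial\beta)_I$ is constant on the fibres, so it is a section of $\Omega^6_X$ over $X_I$. The cocycle $c$ represents $[\omega]$.

The $R_i$ are linear over the functions on the base, and they are bounded if we allow an arbitrarily small loss of radius. Therefore
\begin{equation}\label{bound}
\sup|c_I|\le C_1\,\max_{i\in I}\ \sup_{T_i^+|X_I}|\omega| ,
\end{equation}
with $C_1$ independent of $\omega$.

If all indices in $I$ are of kind (a), then all $\beta_{I'}$ with $I'\subset I$ lie in $\JJ^\bullet$, because $\omega$ does. Then $c_I$ is a multiple of $\theta$ and constant on fibres where $\theta$ has a zero, so $c_I=0$. If $I$ contains an index of kind (c), or the polydisc at a point $t\neq s$, then \eqref{bound} shows that $c_I$ is $O((1+\eta)^k\varepsilon)$.

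One set $I_s$ remains, consisting of the polydisc at $s$ and its six neighbours. Let $c^0$ be the result of the construction for $I_s$ with $\omega$ replaced by
$$
\omega^0=p^6\det(1-\delta z)^k\,a(-p\delta)\,b(z)\,d\delta\,dz .
$$
By \eqref{model} and \eqref{bound} the difference $c_{I_s}-c^0$ is also $O((1+\eta)^k\varepsilon)$. Extended by zero, $c^0$ is a cocycle. The trace is continuous on cocycles, since the coboundaries form a closed subspace of finite codimension. It thus suffices to show that $\Tr\,[c^0]=J_k(a,b)$.

\emph{The residue.} We may assume that $a$ and $b$ are monomials. The homotopies in question are then given by universal formulas with coefficients in $\QQ[z][1/z_{ij}]$. So $c^0$ is $dz$ times a Laurent polynomial over $\QQ$. A monomial that is regular in one of the variables gives a coboundary. The others represent the usual generalized fractions in the local cohomology at the point $z=0$. Hence $\Tr\,[c^0]$ is, up to a universal sign, the coefficient of $dz/\prod z_{ij}$ in $c^0$.

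We calculate this rational number over $\CC$. Consider the Lipschitz map
$$
\sigma(z)=\bar z/\max(1,\|z\|^2).
$$
Substituting $\sigma$ for $\delta$ and $\bar\partial\sigma$ for $d\delta$ defines a map $\sigma^*$ from the relative de Rham complex to the Dolbeault complex of currents. It is the identity on functions of $z$. Outside $\overline{\DD}$ we have $\det(1-\sigma(z)z)=0$, since $\|z\|^2$ is an eigenvalue of $\bar zz$. So $\sigma^*$ kills $\JJ^\bullet$ there.

Now cover $\CC^6$ by itself and the six sets $\{z_{ij}\neq 0\}\setminus\overline{\DD}$. The \v{C}ech--Dolbeault cochains that vanish on the subcovering formed by these six sets calculate the cohomology with support in $\overline{\DD}$. The cochain $\sigma^*\beta$ for $\omega^0$ is one of them, and it shows that $c^0$ and $\sigma^*\omega^0$ have the same class in $H^6_{\overline{\DD}}(\CC^6,\Omega^6)$. The residue of $c^0$ is therefore
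$$
\pm(2\pi i)^{-6}\int_{\DD}\sigma^*\omega^0=\pm\, p^6\,\bigl(a(-p\,\cdot\,),b\bigr)_k .
$$
This fixes the sign in $J_k$ and finishes the proof.
\end{proof}

\section{Forms with a prescribed expansion}

In order to apply Proposition \ref{local} we need sections for which $\varepsilon$ decreases exponentially with $k$.

\begin{lemma}\label{peak}
Let $s\in\Sigma$, with a coordinate $z$ and a frame $e$ as above. Let $\kappa>0$ be sufficiently small and put $N=\lfloor\kappa k\rfloor$. For all large $k$ and each $b\in W[z]$ there is a section $g$ of $\Omega^6\otimes L^k$ on $X\otimes\CC_p$ such that
\begin{enumerate}
\item $|g-b\,e^kdz|\le p^{-N/12}$ on $\Delta_s$, and $|g|\le p^{-N/12}$ on $\Delta_t$ for $t\neq s$;
\item $|g|\le p^{N/4}$ everywhere, and $|g|\le p^{-N/3}$ where $|\chi|\le\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift the points of $\Sigma$ to disjoint sections of the affine scheme $U\otimes W$. Choose a regular function $\xi$ on it that is $1$ on the section through $s$ and $0$ on the others. Choose regular functions $\zeta_1,\dots,\zeta_6$ that are local coordinates along the section through $s$. For $0\le j<9$ choose a section $\tau_j$ of $\Omega^6\otimes L^j$ on $U\otimes W$ that does not vanish at $s$. There is an integer $c_1$ such that all of these become regular on $X\otimes W$ after multiplication by $\chi^{c_1}$.

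Write $k=9m+j$. The function $\psi=b\,e^kdz/(\chi^m\tau_j)$ is bounded by $1$ on the polydisc $|\zeta|<p^{-1/4}$ at $s$. So its Taylor coefficients of degree $i$ are at most $p^{i/4}$ in absolute value. Let $\psi_N$ be the sum of its terms of degree less than $N$. On $\Delta_s$ we have $|\psi-\psi_N|\le p^{-N/12}$. Let $q_N\in\ZZ[\xi]$ be the polynomial of degree less than $2N$ that is $0$ modulo $\xi^N$ and $1$ modulo $(1-\xi)^N$. We put
$$
g=\chi^m\,\tau_j\;q_N(\xi)\;\psi_N(\zeta).
$$
We have $|q_N(\xi)-1|\le p^{-N/3}$ on $\Delta_s$ and $|q_N(\xi)|\le p^{-N/3}$ on the other $\Delta_t$. This gives (1). If $m\ge 3c_1N$, then $g$ is regular on $X$ and $|g|\le p^{N/4}|\chi|^{m-3c_1N}$. For small $\kappa$ this gives (2).
\end{proof}

\section{Serre's obstruction}\label{serre}

We first produce minimal quartics, using a family studied by Auer and Top \cite{AT}.

\begin{lemma}\label{example}
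Let $p\equiv 2\pmod 3$ be an odd prime such that $-13$ is a square modulo $p$, and let $t\in\FF_{p^2}$ satisfy $t^2-t+1=0$. Then
$$
x^4+y^4+z^4=(t+1)(x^2y^2+y^2z^2+z^2x^2)
$$
is a minimal quartic over $\FF_{p^2}$.
\end{lemma}

\begin{proof}
The curve is smooth since $t\neq 0,1,-3$. Its Jacobian is isogenous to the product of the Jacobians of its quotients by the three sign changes. Each quotient is
$$
v^2=(t+3)\bigl((t-1)(x^4+1)+2(t+1)x^2\bigr),
$$
and its Jacobian is the quadratic twist by $t+3$ of $y^2=x(x-1)(x-t)$. Translating $x$ by $(1+t)/3$ shows that the latter curve is the twist by $(1+t)/3$ of $y^2=x^3+1$, which has Frobenius $-p$ over $\FF_{p^2}$. The norm of $(t+3)(1+t)/3$ to $\FF_p$ is $13/3$. This is not a square, because $-13$ is a square and $-3$ is not. So the Frobenius of our Jacobian is $+p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Let $s\in U(\overline{\FF}_p)$ be a point over a minimal quartic and $s'=F(s)$. The $\FF_{p^2}$-structure of the quartic gives an element $\gamma_0\in\Gamma$ with $\gamma_0F(s')=s$. With this identification the Frobenius at $s'$ is a map $\varphi'\colon D\to D'$, and minimality says that
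\begin{equation}\label{minimal}
\varphi\varphi'=p,\qquad\varphi'\varphi=p .
\end{equation}
In particular $s$ and $s'$ are superspecial.

The points $s$ and $s'$ have the same stabilizer $A\subset\Gamma$, the automorphism group of the quartic. Its order is prime to $p$, since $p>7$. So we can choose the normal form \eqref{normal} at $s$ such that the spans of the $e'_i$ and of the $v'_i$ are stable under $A$. Then $A$ acts linearly on $z$ and $z'$. These actions are faithful, because no non-trivial automorphism of a plane quartic acts on the differentials by a scalar.

From \eqref{normal} and \eqref{minimal} we get
$$
\varphi'e_i=p\,v'_i,\qquad\varphi'v_i=-e'_i .
$$
Thus a normal form at $s'$ is given by the bases $e_i,v_i$ and $-e'_i,-v'_i$. It has the same coordinates $z$ and $z'$ as before, but the frame $e'$ is replaced by $-e'$. (For a maximal quartic there would be no change of sign.)

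Let $N$ be as in Lemma \ref{peak} and $d=\lfloor N/20\rfloor$. Let $\mathcal P$ be the $W$-module of $A$-invariant expressions $b(z)\,e^kdz$ with $b\in W[z]$ of degree at most $d$, and define $\mathcal P'$ similarly at $s'$. Because $A$ acts faithfully, their ranks are at least $c\,k^6$ for some $c>0$ and all large $k$.

By \eqref{normal} the spans of the $e_i$ and of the $e'_i$ are dual representations of $A$. The form $(\ ,\ )_k$ is invariant under the unitary group, hence under $\mathrm{GL}(3)$ acting dually on its two arguments. So $J_k$ is $A$-invariant. Taking invariants is exact on $W[A]$-modules. Hence by \eqref{kernel} the matrix of $J_k$ on $\mathcal P'\times\mathcal P$ is invertible over $W[1/p]$, and the entries of its inverse are at most $p^{d+6}$ in absolute value.

For $a\in\mathcal P'$ and $b\in\mathcal P$ let $f$ and $g$ be the sections given by Lemma \ref{peak} at $s'$ and at $s$. The sums $f^\Gamma=\sum_\gamma\gamma^*f$ and $g^\Gamma=\sum_\gamma\gamma^*g$ lie in $S_k$, and
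$$
B(f^\Gamma,g^\Gamma)=\#\Gamma\sum_{\gamma}B(\gamma^*f,g),\qquad
B(g^\Gamma,f^\Gamma)=\#\Gamma\sum_{\gamma}B(\gamma^*g,f).
$$
To the terms of the first sum we apply Proposition \ref{local} at $s$, with the polynomials $(a,b)$ if $\gamma\in A$ and $(0,b)$ otherwise. To those of the second sum we apply it at $s'$, with $(b,(-1)^ka)$ if $\gamma\in A\gamma_0$ and $(0,(-1)^ka)$ otherwise. In every case Lemma \ref{peak} gives $\varepsilon\le p^{-N/12}$. If $\eta$ is small and $k$ is large, all errors are at most $p^{-N/15}$. Since $k$ is odd and $J_k$ is symmetric, we obtain
$$
\Bigl|\,\frac{B(f^\Gamma,g^\Gamma)-B(g^\Gamma,f^\Gamma)}{2\,\#\Gamma\,\#A}-J_k(a,b)\Bigr|\le p^{-N/15}.
$$
Let $a$ and $b$ run through bases of $\mathcal P'$ and $\mathcal P$. For large $k$ we have $d+6<N/15$, so the matrix with entries $B(f^\Gamma,g^\Gamma)-B(g^\Gamma,f^\Gamma)$ is invertible. Its size is at least $c\,k^6$.
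\end{proof}

\section{Motives and Hecke operators}

We end with some consequences. The first shows that the Hecke theory of elliptic modular forms has no counterpart on $S_k$.

\begin{corollary}
Let $p$ and $k$ be as in Theorem \ref{main}, and consider any set of Galois-equivariant endomorphisms of $T_k$ that are self-adjoint for the cup product. Then common eigenforms in $S_k$ with pairwise distinct systems of eigenvalues span a subspace of codimension at least $c\,k^6$.
\end{corollary}

\begin{proof}
The endomorphisms commute with $\varphi$, so they are self-adjoint for $B$. Two such eigenforms therefore satisfy $B(f,g)=B(g,f)=0$, and $B$ is symmetric on their span. Now apply Theorem \ref{rank}.
\end{proof}

Theorem \ref{main} concerns the Galois representations themselves. They are expected to be semisimple, but this is not known, and we do not prove the statement for their semisimplifications. The difficulty disappears in Andr\'e's category of motives over $\QQ$ with coefficients in $\overline{\QQ}$, which is semisimple \cite{And}. There the result does not mention a prime.

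\begin{corollary}\label{motive}
For all sufficiently large odd $k$ the motive $h^w(\Mb_{3,3k})$ has a simple summand with $h^{w,0}\neq 0$ that either has $h^{w,0}\ge 2$ or has no alternating self-duality. The numbers $h^{w,0}$ of such summands, counted with multiplicity, add up to at least $c\,k^6$.
\end{corollary}

\begin{proof}
Take $p=11$. Morphisms in this category are built from algebraic cycles and inverses of Lefschetz operators, so they commute with the comparison isomorphism and hence with $\varphi$. The proof of Lemma \ref{symmetric} then shows that $\langle\varphi f,g\rangle$ is symmetric on the $F^w$ of the sum of all the other simple summands. We conclude by Theorem \ref{rank}.
\end{proof}

These motives occur in every higher genus. For $g\ge 4$ the gluing map
$$
\iota\colon\Mb_{3,n}\times\Mb_{g-3,2}\to\Mb_{g,n}
$$
is a closed immersion, and $\iota^*\iota_*(\alpha\otimes 1)=-\psi\alpha\otimes 1-\alpha\otimes\psi'$, with $\psi$ and $\psi'\neq 0$ the cotangent classes at the node. Hence $h^w(\Mb_{3,n})(-1)$ is a summand of $h^{w+2}(\Mb_{g,n})$.

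\begin{remark}
We expect the first alternative in Corollary \ref{motive} to be the one that occurs, but our method does not separate the two, and we have not made the bound on $k$ explicit. The Langlands conjectures still attach automorphic representations of level one to these motives. Our result says that they cannot all be regular and self-dual, or tensor constructions on such.
\end{remark}

\begin{thebibliography}{99}

\bibitem{And} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).

\bibitem{AT} R. Auer, J. Top, \emph{Some genus 3 curves with many points}, in: Algorithmic Number Theory (Sydney, 2002), Lecture Notes in Comput. Sci. 2369.

\bibitem{BB} M. Barcau, A. Buium, \emph{Siegel differential modular forms}, Int. Math. Res. Not. (2002).

\bibitem{BC} J. Bella\"iche, G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).

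\bibitem{BFG} J. Bergstr\"om, C. Faber, G. van der Geer, \emph{Siegel modular forms of degree three and the cohomology of local systems}, Selecta Math. 20 (2014).

\bibitem{BvdG} J. Bergstr\"om, G. van der Geer, \emph{The Euler characteristic of local systems on the moduli of curves and abelian varieties of genus three}, J. Topol. 1 (2008).

\bibitem{CR} G. Chenevier, D. Renard, \emph{Level one algebraic cusp forms of classical groups of small rank}, Mem. Amer. Math. Soc. 237 (2015).

\bibitem{CFG} F. Cl\'ery, C. Faber, G. van der Geer, \emph{Concomitants of ternary quartics and vector-valued Siegel and Teichm\"uller modular forms of genus three}, Selecta Math. 26 (2020).

\bibitem{Col} R. Coleman, \emph{A $p$-adic inner product on elliptic modular forms}, in: Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.

\bibitem{DI} P. Deligne, L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

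\bibitem{FP} C. Faber, R. Pandharipande, \emph{Tautological and non-tautological cohomology of the moduli space of curves}, in: Handbook of Moduli I, International Press, 2013.

\bibitem{Fal} G. Faltings, \emph{Crystalline cohomology and $p$-adic Galois-representations}, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

\bibitem{FK} J. Faraut, A. Kor\'anyi, \emph{Function spaces and reproducing kernels on bounded symmetric domains}, J. Funct. Anal. 88 (1990).

\bibitem{vdG} G. van der Geer, \emph{Curves over finite fields and moduli spaces}, arXiv:2112.08704.

\bibitem{Hua} L. K. Hua, \emph{Harmonic Analysis of Functions of Several Complex Variables in the Classical Domains}, Amer. Math. Soc., 1963.

\bibitem{Ich} T. Ichikawa, \emph{Teichm\"uller modular forms of degree 3}, Amer. J. Math. 117 (1995).

\bibitem{Iha} Y. Ihara, \emph{On modular curves over finite fields}, in: Discrete Subgroups of Lie Groups and Applications to Moduli, Oxford Univ. Press, 1975.

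\bibitem{Kat} K. Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in: Algebraic Analysis, Geometry, and Number Theory, Johns Hopkins Univ. Press, 1989.

\bibitem{Kib} J. Kibelbek, \emph{On Atkin and Swinnerton-Dyer congruences for noncongruence modular forms}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem{LS} K. Lauter, \emph{The maximum or minimum number of rational points on genus three curves over finite fields}, with an appendix by J-P. Serre, Compos. Math. 134 (2002).

\bibitem{Pet} D. Petersen, \emph{Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. 275 (2015).

\bibitem{PdJ} M. Pikaart, A. J. de Jong, \emph{Moduli of curves with non-abelian level structure}, in: The Moduli Space of Curves, Progr. Math. 129, Birkh\"auser, 1995.

\bibitem{Shi} A. Shiho, \emph{Crystalline fundamental groups II. Log convergent cohomology and rigid cohomology}, J. Math. Sci. Univ. Tokyo 9 (2002).

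\bibitem{Tai} O. Ta\"ibi, \emph{The Euler characteristic of $\ell$-adic local systems on $\A_n$}, preprint.

\bibitem{Tsu} T. Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).

\end{thebibliography}

\end{document}
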